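\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pra}[1]{\Pr\left\{#1\right\}}
\newcommand{\SMALLv}{\mathrm{SMALL}}
\newcommand{\Gnmp}{\mathcal{G}(n,m,p)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{Finding Hamilton cycles in expanders by random rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The classical algorithms for finding Hamilton cycles in random graphs rotate and extend a path. Their analyses rely on expansion, but also on the randomness of the input. We show that spectral expansion alone is enough. For every $\eps>0$ there is $\rho>0$ such that, on every $d$-regular graph with $n$ vertices whose nontrivial eigenvalues are at most $\rho d$ in absolute value, rotating and extending an arbitrary initial path at random produces a Hamilton cycle in at most $n^{2+\eps}$ expected steps. The degree may be constant. We also give an algorithm which finds a Hamilton cycle in every such graph in almost linear time $O(n^{1+\eps})$. The first result extends to irregular graphs and covers random intersection graphs at the threshold for minimum degree two.
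\end{abstract}

\section{Introduction}

The rotation--extension technique of \citet{Posa} is the basis of the classical algorithms for finding Hamilton cycles in random graphs, such as the randomised algorithm of \citet{AV} and algorithm HAM of \citet{BFF}. It also works in models with dependent edges. In the random intersection graph $\Gnmp$ of \citet{KSS}, each of $n$ vertices chooses each of $m$ features independently with probability $p$, and two vertices are adjacent if they share a feature. \citet{Ryb} proved that HAM succeeds on $\Gnmp$ from the threshold for minimum degree two onwards.

The analyses of HAM have two parts. Expansion shows that rotations produce many pairs of ends. The randomness of the graph then shows that one of these pairs is an edge. The second part has to be redone for each model, and it is not available for a fixed graph. We ask whether it is needed at all.

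The natural test is the class of $(n,d,\lambda)$-graphs. These are the $d$-regular graphs on $n$ vertices in which all eigenvalues but the largest are at most $\lambda$ in absolute value. \citet{KS} used rotations to prove that they are Hamiltonian if $d/\lambda\ge(\ln n)^{1-o(1)}$, and conjectured that a large constant ratio suffices; see also \citet{HKS}. \citet{GMS} added absorbers and reached a ratio of order $(\ln n)^{1/3}$. The conjecture was proved by \citet{DMMPS}, who also obtained a polynomial time algorithm. They explain that rotating a single path seems too hard to carry through, because rotations at its two ends interfere. Instead they rotate a forest of many paths and join these through an embedded sorting network. For degrees at least polylogarithmic, Hamiltonicity under weaker spectral assumptions has since been proved by \citet{BJ} and \citet{Muy}.

In this article we prove that rotations of a single path do suffice when $d/\lambda$ is a large constant, and that they may be chosen blindly at random. We then use this to find a Hamilton cycle in almost linear time. Such running times are known for random inputs \citep{AV,NSS}. To our knowledge, neither result was known for all expanders.

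Limits are taken as $n\to\infty$, and an event holds \emph{with high probability} if its probability tends to one. Vectors are rows, $\one$ is the all-ones vector, and $\|\cdot\|$ is the Euclidean norm or the associated operator norm.

\section{Main results}

We study the following algorithm, which we call RE. Its input is a connected graph $G$ with $n$ vertices and minimum degree at least two, together with a path $P$ in $G$ which has at least one edge. It remembers only the current path and repeats the following \emph{step}.

\begin{quote}
Choose an end of $P$ by a fair coin and write $P=(u_1,\ldots,u_k)$, where $u_k$ is the chosen end. Choose a \emph{pivot} $z$ uniformly among the neighbours of $u_k$ other than $u_{k-1}$.
\begin{itemize}
\item If $z$ is not on $P$, append it to $P$.
\item If $z=u_i$ with $2\le i\le k-2$, \emph{rotate}: replace $P$ by $(u_1,\ldots,u_i,u_k,u_{k-1},\ldots,u_{i+1})$.
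\item If $z=u_1$, close $P$ to a cycle. If $k=n$, output the cycle. Otherwise take any edge $uv$ with $u$ on the cycle and $v$ outside it, delete an edge of the cycle at $u$, and add $uv$.
\end{itemize}
\end{quote}

To include random graphs at the threshold, we allow some vertices of very low degree. Let $K\ge2$ and $0<\rho<1/2$. A graph with vertex set $V$, $|V|=n$, and adjacency matrix $A$ is a \emph{$(K,\rho)$-expander} if for some $d>0$, with
\[
\SMALLv=\{v\in V:\deg(v)-1<d/K\},
\]
it has the following properties.
\begin{itemize}
\item[{\bf P1}] $2\le\deg(v)\le Kd$ for all $v\in V$.
\item[{\bf P2}] $\|A-\frac dn\one^{T}\one\|\le\rho d$.
\item[{\bf P3}] Every $v\in V$ has at most $\rho(\deg(v)-1)$ vertices of $\SMALLv$ at distance one or two.
\end{itemize}
Vertices outside $\SMALLv$ are called \emph{large}. An $(n,d,\lambda)$-graph with $d\ge2$ and $\lambda\le\rho d$ is a $(2,\rho)$-expander in which all vertices are large.

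\begin{thm}\label{ThmRE}
For all $K\ge2$ and $\eps>0$ there is $\rho>0$ such that, on every $(K,\rho)$-expander with $n$ vertices and from every initial path, RE finds a Hamilton cycle in at most $n^{2+\eps}$ expected steps.
\end{thm}

If RE is preceded by a suitable preparation, the exponent drops to almost the best possible value.

\begin{thm}\label{ThmFast}
For every $\eps>0$ there are $\rho>0$ and a randomised algorithm which, given the adjacency arrays of any $(n,d,\lambda)$-graph with $d\ge2$ and $\lambda\le\rho d$, with high probability finds a Hamilton cycle in time $O(n^{1+\eps})$.
\end{thm}

The bound does not depend on $d$, so for dense graphs it is sublinear in the size of the input. For random intersection graphs we obtain the following result.

\begin{thm}\label{ThmRIG}
Let $\ln n=o(m)$, $mp^2\le1$ and $mp(1-(1-p)^{n-1})\ge(1-o(1))\ln n$. For every fixed $\rho$, with high probability $\Gnmp$ either has a vertex of degree less than two or is a $(2000,\rho)$-expander.
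\end{thm}

Thus RE needs $n^{2+o(1)}$ expected steps in the range in which \citet{Ryb} showed that HAM finds a Hamilton cycle in time $O(n^{4+\eps})$.

\begin{rem}
Our proof of Theorem~\ref{ThmRE} is self-contained. In particular, it gives a short proof of the Krivelevich--Sudakov conjecture without absorbers or sorting networks. The existence theorem of \citet{DMMPS} holds under vertex expansion only, and we do not know whether rotations suffice under that weaker assumption.
\end{rem}

The main idea is as follows. An end needs about $\ln n$ rotations to reach a linear number of vertices, and these rotations may cut every long subpath. For a given initial path we do not rule this out. However, rotations form a reversible Markov chain. By averaging over its whole state space, we show that the chain must often visit paths from which it can go on rotating indefinitely while one subpath of linear length stays intact. From such a path the two ends can be moved into different halves of that subpath, where they no longer interfere.

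Section~\ref{SecNotation} collects conventions and simple estimates. In Section~\ref{SecProperties} we show that the ends of a path spread over the graph. Section~\ref{SecCores} contains the averaging argument, and Section~\ref{SecTime} completes the proof of Theorem~\ref{ThmRE}. Theorem~\ref{ThmFast} is proved in Section~\ref{SecFast} and Theorem~\ref{ThmRIG} in the Appendix.

\section{Notation and important facts}\label{SecNotation}

Let $G$ be a $(K,\rho)$-expander and let $e_v$ be the unit vector of a vertex $v$. Testing {\bf P2} on $e_u-e_v$ for an edge $uv$, and on $\one$, gives $1/\rho\le d\le2n$.

By a \emph{constant} we mean a positive number depending only on $K$. The letters $c$ and $C$ denote constants which may change from line to line. We assume that $\eps<1$, that $\rho$ is small in terms of $K$ and $\eps$, and that $n$ is large in terms of $\rho$. The last assumption is harmless: for $\rho'<\rho$, a $(K,\rho')$-expander is a $(K,\rho)$-expander with at least $1/(2\rho')$ vertices. Set
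\[
t=\lceil\ln n/\ln(1/\rho)\rceil .
\]
Then $\rho^t\le1/n$, and each constant $C$ that we use satisfies
\begin{equation}\label{EqT}
C^t\le n^{\eps/10}.
\end{equation}

For nonnegative vectors $f$ and $g$, property {\bf P2} gives
\begin{equation}\label{EqMix}
\Bigl|fAg^T-\frac dn\|f\|_1\|g\|_1\Bigr|\le\rho d\,\|f\|\,\|g\|.
\end{equation}
It follows that $G$ is connected. Indeed, by \eqref{EqMix} a component with at most $n/2$ vertices has at most $2\rho^2n$ vertices. By {\bf P3} its large vertices induce a nonempty graph of minimum degree at least $d/(2K)$. By \eqref{EqMix} that graph has average degree at most $(2\rho^2+\rho)d$, which is a contradiction.

Let $F$ be any graph on $V$ with maximum degree at most two, not necessarily a subgraph of $G$. We write $N_F[Z]$ for the set of vertices which are in $Z$ or $F$-adjacent to a vertex of $Z$. Let $M$ be the sum of the identity and the adjacency matrix of $F$, and put $B=(K/d)AM$. For $f\ge0$, properties {\bf P1} and {\bf P2} give
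\begin{equation}\label{EqB}
\|fB\|_1\le3K^2\|f\|_1,\qquad
\|fB\|\le3K\Bigl(\frac{\|f\|_1}{\sqrt n}+\rho\|f\|\Bigr).
\end{equation}
Since $1+\rho\le K$, induction on $r$ yields
\begin{equation}\label{EqPower}
\|e_vB^r\|\le a_r:=(3K\rho)^r+\frac{(3K^2)^r}{\sqrt n}.
\end{equation}
In particular, all entries of $B^r$ are at most $a_r$.

\section{Graph properties}\label{SecProperties}

We will follow the ends of a path in several settings, so we first describe what these have in common. Fix $F$ as above. One or two \emph{tokens} start at large vertices, which belong to a fixed set $V_0$ of at most four vertices. A random process runs in \emph{rounds} and may stop at any moment. In each round each token makes at most one \emph{move}: it chooses a pivot among the $G$-neighbours of its position and then goes to a new position. The tokens move one after the other, in an order which may be random.

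The vertices of $V_0$, the pivots and the positions are called \emph{used}. A pivot is \emph{fresh} if it is neither equal nor $F$-adjacent to a previously used vertex. Some rule decides whether a round is \emph{accepted}. This rule may depend on the history up to the end of the round and on an auxiliary random variable $\chi$. Let $E_s$ be the event that the first $s$ rounds are accepted and all their pivots are fresh.

\begin{lem}\label{LemSpread}
Let $\gamma\le1$ be a constant. Suppose that the following hold for $1\le s\le t$.
\begin{itemize}
\item[(i)] Given $\chi$ and the past, a token at a large vertex chooses any given pivot with probability at most $K/d$.
\item[(ii)] On $E_s$, in round $s$ each token moves to a large vertex which is $F$-adjacent to its pivot.
\item[(iii)] Given $E_{s-1}$, with probability at least $\gamma$ round $s$ is accepted or has a pivot which is not fresh.
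\end{itemize}
Then $\Pra{E_t}\ge(\gamma/2)^t$. Moreover, fix a token and let $f_s(v)$ be the probability, given $\chi$, that $E_s$ holds and the token is at $v$ after round $s$. Then
\begin{equation}\label{EqFlat}
\E\|f_t\|\le\frac{Q}{\sqrt n}\Pra{E_t},\qquad\text{where } Q=13K/\gamma .
\end{equation}
Consequently, if a set $Z$ is determined by $\chi$ and $|Z|\le2\rho n$, then, given $E_t$, all tokens finish outside $Z$ with probability at least $1/2$.
\end{lem}

The induction in the proof is modelled on the counting argument of \citet{Ros}.

\begin{proof}
Write $\phi_s=\Pra{E_s}$, so that $\phi_0=1$. Let $0\le j<s$, and condition on $\chi$ and on a history of $j$ rounds which satisfies $E_j$. Fix a vertex $u$ and a token. By (i) and (ii), the probability that $E_{s-1}$ holds and this token chooses a pivot in $N_F[\{u\}]$ in round $s$ is at most an entry of $B^{s-j}$. Hence it is at most $a_{s-j}$.

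Each round adds at most four used vertices, and so does $V_0$, which we count as round $0$. Also, the second pivot of a round is equal or $F$-adjacent to one of the two vertices used by the first move with conditional probability at most $2a_1$. Therefore, by (iii),
\[
\phi_s\ge\gamma\phi_{s-1}-10\sum_{r=1}^sa_r\phi_{s-r}.
\]
Suppose that $\phi_j\ge(\gamma/2)\phi_{j-1}$ for $1\le j<s$. Then $\phi_{s-r}\le(2/\gamma)^r\phi_{s-1}$. By \eqref{EqT} and the choice of $\rho$,
\[
10\sum_{r=1}^t(2/\gamma)^ra_r\le10\sum_{r\ge1}(6K\rho/\gamma)^r+\frac{10t(6K^2/\gamma)^t}{\sqrt n}\le\frac\gamma2 .
\]
Thus $\phi_s\ge(\gamma/2)\phi_{s-1}$ for all $s\le t$, which proves the first claim.

By (i) and (ii) we have $f_s\le f_{s-1}B$ entrywise, and $\E\|f_{s-1}\|_1=\phi_{s-1}$. Put $r_s=\sqrt n\,\E\|f_s\|/\phi_s$. By \eqref{EqB},
\[
r_s\le\frac{6K}\gamma(1+\rho r_{s-1})\le\frac{6K}\gamma+\sqrt\rho\,r_{s-1}.
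\]
As $r_0=\sqrt n$ and $\rho^{t/2}\le n^{-1/2}$, we get $r_t\le12K/\gamma+1\le Q$. Finally, by the Cauchy--Schwarz inequality, given $E_t$ a token finishes in $Z$ with probability at most $\sqrt{2\rho n}\,\E\|f_t\|/\phi_t\le Q\sqrt{2\rho}\le1/4$.
\end{proof}

Next we confine a token to a prescribed set of linear size. The cleaning procedure below, and the plan of rotating the two ends in separate intact parts of the path, are as in \citet{KS}.

\begin{lem}\label{LemClean}
Let $\alpha$ be a constant and let $R\subseteq V$ satisfy $|R|\ge\alpha n$. There is a set $Z=Z(F,R)\supseteq\SMALLv$ with $|Z|\le\rho n$ such that every vertex outside $Z$ has at least $\alpha d/2$ neighbours in $R^*=R\setminus N_F[Z]$.
\end{lem}

\begin{proof}
Let $\deg_X(v)$ be the number of neighbours of $v$ in $X\subseteq V$. By {\bf P2},
\begin{equation}\label{EqVar}
\sum_{v\in V}\bigl(\deg_X(v)-d|X|/n\bigr)^2\le\rho^2d^2n.
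\end{equation}
Vertices of $\SMALLv$ have degree at most $2d/3$, so $|\SMALLv|\le9\rho^2n$. Start with $Z=\SMALLv$ and add vertices which violate the conclusion, one at a time. Suppose that $|Z|$ reaches $\lfloor\rho n\rfloor$. At that moment $|R^*|\ge3\alpha n/4$. Since $R^*$ only shrinks, each added vertex has fewer than $\alpha d/2$ neighbours in it. By \eqref{EqVar} there are at most $16\rho^2n/\alpha^2$ such vertices. Hence $\lfloor\rho n\rfloor\le(9+16/\alpha^2)\rho^2n$, which is false.
\end{proof}

\begin{lem}\label{LemMeet}
Let $\alpha$ be a constant and $|R_1|,|R_2|\ge\alpha n$. Consider two independent processes with one token each. In process $i$ the token starts outside $Z(F,R_i)$, and $V_0$ consists of its starting position. Suppose that each pivot is uniform among all neighbours of the token, or among all but one of them. Suppose also that, as long as its pivots are fresh and lie in $R_i^*$, token $i$ moves to an $F$-neighbour of its pivot.

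Then with probability at least $c^td/n$ each token $i$ makes $t$ moves with fresh pivots in $R_i^*$, and the two final positions are adjacent in $G$.
\end{lem}

\begin{proof}
Accept a move of token $i$ if its pivot is in $R_i^*$. On $E_s$ the token is outside $Z(F,R_i)$, and so at a large vertex. Its next move is then accepted with probability at least $(\alpha d/2-1)/(Kd)\ge\alpha/(4K)$. Thus Lemma~\ref{LemSpread} applies to each process, with no auxiliary variable.

Both events $E_t$ hold with probability at least $c^t$. Given them, the final positions are independent, and by \eqref{EqFlat} their laws $g_1,g_2$ have norm at most $Q/\sqrt n$. By \eqref{EqMix} they are adjacent with probability
\[
g_1Ag_2^T\ge(1-\rho Q^2)\frac dn\ge\frac d{2n}.\qedhere
\]
\end{proof}

\section{Cores}\label{SecCores}

A \emph{stage} of RE is a sequence of rotations followed by the first step which is not a rotation. Until that step the vertex set $U$ of the path is fixed. Let $k=|U|$, and let $\Omega$ be the set of all paths of $G$ with vertex set $U$, regarded as sequences.

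For $P,P'\in\Omega$, let $H_1(P,P')$ be the probability that a step at the first end of $P$ is a rotation which produces $P'$; the last end remains last. Define $H_2$ in the same way for the last end. These matrices are substochastic, and a stage evolves according to $H=(H_1+H_2)/2$. Put
\[
S=(H_1H_2+H_2H_1)/2 .
\]
Thus $S$ describes one rotation at each end, in a random order.

If $P$ has ends $x$ and $y$, let $\pi(P)=(\deg(x)-1)(\deg(y)-1)\ge1$. A rotation is undone by a rotation with the same pivot. (This reversibility is also used, for linear forests, by \citet{CDGHMM}.) If a rotation which keeps the first end $x$ turns $P$ into $P'$, then
\[
\pi(P)H_2(P,P')=\deg(x)-1=\pi(P')H_2(P',P).
\]
The same argument applies to $H_1$. Hence $H_1$, $H_2$, $H$ and $S$ act on functions on $\Omega$ as self-adjoint contractions for the inner product $\langle f,g\rangle=\sum_P\pi(P)f(P)g(P)$. We denote the corresponding norm by $\|\cdot\|_\pi$.

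A \emph{window} of $P$ is a subpath with $\lceil k/5\rceil$ vertices, regarded as an undirected graph. A \emph{core} is a nonempty set $\mathcal C\subseteq\Omega$ such that
\begin{itemize}
\item[{\bf C1}] all paths in $\mathcal C$ have a common window;
\item[{\bf C2}] $\sum_{P'\in\mathcal C}S(P,P')\ge1/64$ for every $P\in\mathcal C$.
\end{itemize}
A path is \emph{good} if it belongs to some core, and \emph{bad} otherwise. The next lemma is the key step. It shows that the chain cannot stay among bad paths for long, and it makes no use of expansion.

\begin{lem}\label{LemBad}
If $f:\Omega\to\mathbb R$ vanishes on all good paths, then $\|Hf\|_\pi^2\le\frac34\|f\|_\pi^2$.
\end{lem}

\begin{proof}
We may assume that $f\ge0$. For a path $J$ with $\lceil k/5\rceil$ vertices, let $\Omega_J$ be the set of bad paths which have $J$ as a window. Let $f_J$ equal $f$ on $\Omega_J$ and zero elsewhere.

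No subset of $\Omega_J$ is a core. By repeatedly removing a path which violates {\bf C2}, we obtain a linear order $\preceq$ on $\Omega_J$ with $\sum_{P'\succeq P}S(P,P')<1/64$ for all $P\in\Omega_J$. By reversibility and the Cauchy--Schwarz inequality,
\begin{align*}
\langle f_J,Sf_J\rangle
&\le2\sum_{P\preceq P'}\pi(P)S(P,P')f(P)f(P')\\
&\le2\Bigl(\sum_{P\preceq P'}\pi(P)S(P,P')f(P)^2\Bigr)^{1/2}
\Bigl(\sum_{P\preceq P'}\pi(P')S(P',P)f(P')^2\Bigr)^{1/2}
\le\frac14\|f_J\|_\pi^2 .
\end{align*}

Every path has $w=k-\lceil k/5\rceil+1>4k/5$ windows, and each of its edges lies in fewer than $k/5$ of them. If $S(P,P')>0$, then at most two edges of $P$ are missing from $P'$, so the two paths share at least $w/2$ windows. Summing over $J$, we get
\[
\frac w2\langle f,Sf\rangle\le\sum_J\langle f_J,Sf_J\rangle\le\frac14\sum_J\|f_J\|_\pi^2=\frac w4\|f\|_\pi^2 .
\]
Since $H^2=(H_1^2+H_2^2)/4+S/2$, it follows that $\|Hf\|_\pi^2=\langle f,H^2f\rangle\le(\frac12+\frac14)\|f\|_\pi^2$.
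\end{proof}

\begin{lem}\label{LemGood}
From a good path, RE ends the stage within $4t+3$ steps with probability at least $c^t/n$.
\end{lem}

\begin{proof}
Let the path belong to a core $\mathcal C$ with common window $J$. We may toss the coins which select the ends in advance. Group the first $2t+2$ steps into pairs, called rounds, and condition on each round using both ends. This event has probability $2^{-t-1}$, and under it every round is governed by $S$.

Accept a round if it consists of two rotations and produces a path in $\mathcal C$ with both ends large. Different rotations at an end $y$ give different new ends, each at distance one or two from $y$. So by {\bf P3} a step rotates to an end in $\SMALLv$ with probability at most $\rho$. Therefore, from any path in $\mathcal C$, a round is accepted with probability at least $1/64-2\rho\ge1/128$.

Fix an accepted outcome of the first round and let $F$ be the resulting path. Regard its two ends as tokens during the next $t$ rounds. Every edge added or removed has both its vertices used. Hence a fresh pivot still has its edges from $F$, and the token moves to one of its $F$-neighbours. Thus Lemma~\ref{LemSpread} applies with $\gamma=1/128$, and $\Pra{E_t}\ge c^t$. Given $E_t$, the law of an end is supported on $U$ and has norm at most $Q/\sqrt n$. This forces $k\ge n/Q^2$.

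Let $e$ be a middle edge of $J$, and let $R_1,R_2$ be the sets of interior vertices of the two paths of $J-e$. Then $|R_i|\ge k/10-3\ge n/(20Q^2)$. The set $Z=Z(J,R_1)\cup Z(J,R_2)$ depends only on $J$. By Lemma~\ref{LemSpread}, with overall probability at least $c^t$, after $2t+2$ steps we have a path $P$ which contains $J$ and has both ends outside $Z$.

The edge $e$ splits $P$ into two pieces, one containing $R_1$ and the other $R_2$. Let token $i$ be the end of $P$ in the piece containing $R_i$. A rotation at this end with a pivot in $R_i$ only rearranges that piece. It changes neither $e$ nor the other piece. With probability $4^{-t}$ the next $t$ coins select token $1$ and the following $t$ coins select token $2$. As long as the pivots of token $i$ lie in $R_i$, the two runs behave as independent processes. They satisfy the assumptions of Lemma~\ref{LemMeet} with $J$ in the role of $F$. So with probability at least $c^td/n$ they produce a path whose ends are adjacent. The next step closes it with probability at least $1/(Kd)$.
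\end{proof}

\section{Running time of RE}\label{SecTime}

There are fewer than $n$ stages, so Theorem~\ref{ThmRE} follows from the next lemma.

\begin{lem}\label{LemStage}
From any initial path, the expected number of steps in a stage is at most $n^{1+\eps}$.
\end{lem}

\begin{proof}
Put $\tau=4t+3$, and let $q=c^t/n$ be the bound from Lemma~\ref{LemGood}. Let $T$ be the least multiple of $100$ which is at least $\max\{400/q,\,20n\ln n\}$. Let $P_i$ be the path after $i\tau$ steps, if the stage has not ended by then.

Whenever $P_i$ is good, the stage ends in the next $\tau$ steps with probability at least $q$. So the expected number of indices $i$ for which $P_i$ is good is at most $1/q$. By Markov's inequality, there are more than $T/100$ of them with probability at most $1/4$.

If there are at most $T/100$ of them and the stage survives $T\tau$ steps, then there is a set $I\subseteq\{0,\ldots,T-1\}$ of size $0.99T$ such that $P_i$ is bad for all $i\in I$. Fix $I$. For $i\in I$ let $D_i$ be multiplication by the indicator of the bad paths, and for $i\notin I$ let $D_i$ be the identity. The probability that the stage survives with $P_i$ bad for all $i\in I$ is the value at $P_0$ of the function
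\[
g=(D_0H^\tau)(D_1H^\tau)\cdots(D_{T-1}H^\tau)1 .
\]
For $i\in I$, Lemma~\ref{LemBad} and self-adjointness give
\[
\|D_iH^\tau\|_\pi\le\|D_iH\|_\pi=\|HD_i\|_\pi\le\sqrt{3/4}.
\]
The other factors are contractions. Moreover $\pi(P_0)\ge1$ and $\|1\|_\pi^2\le n^2\,n!\le n^{2n}$. Therefore
\[
g(P_0)\le\|g\|_\pi\le(3/4)^{0.495T}n^n\le0.87^Tn^n .
\]
There are at most $(100e)^{T/100}\le1.06^T$ choices of $I$, and $(1.06\cdot0.87)^Tn^n\le e^{-0.08T}n^n\le1/4$.

Thus, from any path, the stage ends within $T\tau$ steps with probability at least $1/2$. Its expected length is at most $2T\tau$, which is at most $n^{1+\eps}$ by \eqref{EqT}.
\end{proof}

\section{An almost linear time algorithm}\label{SecFast}

By Lemma~\ref{LemStage}, a single stage takes almost linear time. To prove Theorem~\ref{ThmFast} we first cover the vertices by $O(\ln n)$ paths, after which only $O(\ln^2n)$ stages are needed. For random graphs, the plan of finding a cover with few components and then merging them is used, for example, by \citet{NSS}.

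We may assume that $G$ is a $(2,\rho)$-expander with $d\le2\ln^2n$ in which all vertices are large. Indeed, suppose that the input has degree $d>\ln^2n$. Mark each entry of each adjacency array independently with probability $\theta=\ln^2n/d$, and keep the marked edges. By skipping geometrically distributed numbers of entries, this takes expected time $n(\ln n)^{O(1)}$. Edges are kept independently with probability $\theta'=2\theta-\theta^2$. By Chernoff's inequality, with high probability all new degrees are $(1+o(1))\theta'd$. If $A'$ is the new adjacency matrix, then $A'-\theta'A$ is a sum of independent centred symmetric matrices of norm at most one, with variance parameter at most $\theta'd$. By the matrix Bernstein inequality \citep[Theorem~1.4]{Tropp}, with high probability its norm is $O(\sqrt{\theta'd\ln n})=o(\theta'd)$. So the reduction costs at most a factor of two in $\rho$.

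Set $b=96t$ and $L=\lfloor n/(100b)\rfloor$. A \emph{frame} is a $2$-factor of the complete graph on $V$ in which every cycle has length at least $L$. A \emph{gap} is an edge of a frame which is not in $G$. We use the following exchange.
\begin{itemize}
\item[$(*)$] Orient the cycles of a frame. If $u\to u'$ and $v\to v'$ are vertex-disjoint arcs, then replacing them by the edges $uv$ and $u'v'$ gives a frame.
\end{itemize}
This holds because the exchange either reverses a part of one cycle or merges two cycles.

For a frame $F$, an \emph{$F$-link} from $x$ to $y$ is a sequence
\[
x=v_0,\ z_1,v_1,\ z_2,v_2,\ \ldots,\ z_{4t},v_{4t},\ z_{4t+1}=y
\]
in which every $v_{i-1}z_i$ is an edge of $G$ and every $z_iv_i$ is an edge of $F$. To \emph{switch} along it is to remove the edges $z_iv_i$ and add the edges $v_{i-1}z_i$.

\begin{lem}\label{LemLinks}
Let $F$ be a frame, let $xy$ be an edge of $F$, and let $x',y'$ be two further vertices. There are at least $c^td^{4t+1}/n$ $F$-links from $x$ to $y$ which have no repeated vertex, avoid $x'$ and $y'$, and are such that removing $xy$ and switching gives a frame.
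\end{lem}

\begin{proof}
List the vertices of $F$ cycle after cycle, each cycle in cyclic order. Cut the list into $b$ \emph{bins} whose sizes differ by at most one. At most $2b$ edges of $F$ join different bins. Call a vertex \emph{deep} if all vertices within $F$-distance $L$ of it lie in its own bin. At most $4bL\le n/25$ vertices are not deep.

Put $V_0=\{x,y,x',y'\}$. Let $\chi$ be a colouring of the bins with $b/3$ white, $b/3$ red and $b/3$ blue bins, chosen uniformly among those in which all bins meeting $V_0$ are white. Let $R_1$ and $R_2$ be the sets of deep red and deep blue vertices. Both have size at least $n/4$. We generate a random link in two parts.

First, place tokens at $x$ and $y$ and move them alternately, independently of $\chi$. We maintain a frame in which the two tokens are adjacent. A token at $u$ chooses a uniformly random $G$-neighbour $z$. If $z$ is not fresh, the process stops. Otherwise orient the current frame, by a fixed rule, so that the other token follows $u$. Let $z'$ follow $z$. Apply $(*)$ to these two arcs and move the token to $z'$. As $z$ is fresh, $zz'$ is an edge of $F$ and $z'$ has not been used.

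Accept a round if all vertices which it uses are white. Given $E_{s-1}$ and the moves up to round $s$, the colouring is uniform subject to at most $4s$ prescribed bins being white. Up to four further bins are then all white with probability at least $((b/3-4t-4)/b)^4\ge4^{-4}$. So Lemma~\ref{LemSpread} applies. With probability at least $c^t$, the event $E_t$ holds and the tokens finish at vertices $x_1,x_2$ outside $Z(F,R_1)\cup Z(F,R_2)$. Fix such an outcome, including $\chi$, and let $F'$ be the current frame. It contains $x_1x_2$, and it agrees with $F$ at all red and blue vertices.

Second, for $i=1,2$ run the token at $x_i$ alone, by the same rule, in its own copy of $F'$. The two runs are independent, and freshness refers to each run separately. By Lemma~\ref{LemMeet}, with probability at least $c^td/n$ each run makes $t$ moves with fresh pivots in $R_i^*$, and the final positions $y_1,y_2$ are adjacent in $G$. Let $F_i$ be the frame at the end of run $i$, and let $U_i$ be the set of vertices other than $x_i$ used in it. Then $U_1$ is red and $U_2$ is blue. The two trajectories and the edge $y_1y_2$ form an $F$-link from $x$ to $y$ which has no repeated vertex and avoids $x',y'$. None of the edges to be added lies in $F$. For $y_1y_2$ this is because all $F$-neighbours of $y_1$ are red, and for the others it follows from freshness. So removing $xy$ and switching gives a $2$-factor $F''$.

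Suppose that $F''$ has a cycle $\Gamma$ shorter than $L$. Let $F^-$ be obtained from $F'$ by removing $x_1x_2$ and the edges $zz'$ of both runs. The components of $F^-$ are cycles of $F'$ and paths with ends in $\{x_1,x_2\}\cup U_1\cup U_2$. So $\Gamma$ alternates between such paths and added edges. Each vertex of $U_i$ is deep or $F$-adjacent to a deep vertex, and is therefore at $F'$-distance at least $L$ from all vertices of other colours. Also, $\Gamma$ contains no path of $F^-$ from $x_1$ to $x_2$, since with $x_1x_2$ this would give a cycle of $F'$ shorter than $L$. Hence each path of $F^-$ on $\Gamma$ has both ends in $U_1$ or both ends in $U_2$. The only added edge between $U_1$ and $U_2$ is $y_1y_2$, and $\Gamma$ cannot cross between these sets exactly once. So $\Gamma$ is a cycle of $F_1$ or of $F_2$, which is impossible. Thus $F''$ is a frame.

We have generated a link of the required kind with probability at least $c^td/n$. A link determines all $4t$ pivots, so any given link is generated with probability at most $(2/d)^{4t}$. The bound follows.
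\end{proof}

\begin{lem}\label{LemCover}
A frame with at most $11$ gaps can be found in expected time $O(n^{1+\eps})$.
\end{lem}

\begin{proof}
We first bound the number of alternating sequences. Let $F$ be a frame and $2t+1\le j\le4t+1$. The number of sequences between two given vertices which alternate $j$ edges of $G$ with $j-1$ edges of $F$ is at most an entry of
\[
(AM)^t\cdot(AM)^{j-2t-1}A\cdot(MA)^t .
\]
By \eqref{EqPower}, the rows of the first factor and the columns of the last have norm at most $C^td^t/\sqrt n$. The middle factor has norm at most $(6d)^{j-2t}$. So the number of these sequences is at most
\begin{equation}\label{EqCount}
C^td^j/n .
\end{equation}

The algorithm starts with any Hamilton cycle of the complete graph and works in \emph{epochs}. Suppose that an epoch begins with a frame $F_0$ which has $k\ge12$ gaps. Let $D$ be the set of their ends, and let $\mathcal L$ be the set of $F_0$-links with both ends in $D$. By \eqref{EqCount},
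\[
|\mathcal L|\le C^tk^2d^{4t+1}/n .
\]

In a \emph{trial} we choose a uniformly random link from $\mathcal L$, say from $x$ to $y$. We check that it is a link of the current frame and has no repeated vertex. We then consider the at most four choices of current gaps $xx'$ and $yy'$ with $x',y'$ distinct and not on the link. For each we test whether removing $xx'$ and $yy'$, adding $x'y'$ and switching gives a frame. If some choice does, we adopt that frame and call the trial a \emph{success}. A success replaces $4t+2$ edges and reduces the number of gaps. The epoch ends after $\lceil\kappa^tk\rceil$ successes, where $\kappa\le1/12$ is a small constant.

We claim that each trial succeeds with probability at least $c^t$. Before a trial, the current frame $F$ has at most $(4t+2)\kappa^tk\le k/2$ edges outside $F_0$. So at least $k/2$ gaps of $F_0$ remain. Orient $F$. There are at least $(k/2)(k/2-3)\ge k^2/8$ ordered pairs of disjoint remaining gaps $x\to x'$, $y\to y'$, and they give different pairs $(x,y)$. For each of them apply $(*)$, and then apply Lemma~\ref{LemLinks} to the resulting frame. The links obtained remove neither $xy$ nor $x'y'$, so they are $F$-links. Each of them would give a success if it were chosen, and altogether there are at least
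\begin{equation}\label{EqGoodLinks}
c^tk^2d^{4t+1}/n
\end{equation}
of them.

Such a link belongs to $\mathcal L$ unless one of its edges $z_iv_i$ is outside $F_0$. Fix this edge, its direction and its index $i$. It splits the link into two parts, the longer of which has $j\ge2t+1$ edges of $G$. The longer part ends in $D$, so by \eqref{EqCount} it can be chosen in at most $2kC^td^j/n$ ways. The shorter part can be chosen in at most $(4d)^{4t+1-j}$ ways. Hence at most $(C\kappa)^tk^2d^{4t+1}/n$ of our links are outside $\mathcal L$, where $C$ does not depend on $\kappa$. For small $\kappa$ this is at most half of \eqref{EqGoodLinks}. The claim follows.

At the start of an epoch we compute, for each vertex and each position in a link, the number of ways to complete an $F_0$-link from there to $D$. This takes $O(ndt)$ operations on integers of polylogarithmic length. Using these numbers and their prefix sums, we can sample from $\mathcal L$ in expected polylogarithmic time. We store the cycles of the frame in balanced search trees which support splitting, concatenation, reversal and size queries. A trial needs $O(t)$ such operations, including those needed to undo a failed test.

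Each epoch multiplies the number of gaps by at most $1-\kappa^t$, so there are $O(\kappa^{-t}\ln n)$ epochs. There are at most $n$ successes in total. The expected time is therefore at most $C^tn(\ln n)^{O(1)}=O(n^{1+\eps})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmFast}]
Take the frame from Lemma~\ref{LemCover}. Delete its gaps, and then one edge from each remaining cycle. This partitions $V$ into at most $11+n/L=O(\ln n)$ paths of $G$. Run RE from a longest of them, keeping the others in reserve. Whenever a stage ends by attaching a new vertex $z$, append at once the longer of the two parts of its reserve path which start at $z$. What is left of that reserve path has at most half as many vertices as before. So there are $O(\ln^2n)$ stages.

By Lemma~\ref{LemStage}, each stage has at most $n^{1+\eps}$ expected steps. A rotation takes polylogarithmic time with balanced search trees, and the last step of a stage takes time $n(\ln n)^{O(1)}$. The total expected time is $O(n^{1+2\eps})$. By Markov's inequality, the time is $O(n^{1+3\eps})$ with high probability. It remains to replace $\eps$ by $\eps/3$.
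\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Theorem~\ref{ThmRIG}]
Put
\[
d_1=nmp^2,\qquad \hat p=1-(1-p^2)^m,\qquad d=n\hat p,\qquad
\Lambda=\frac{\ln n}{\ln\ln n}\max\{np,4\}.
\]
Then $d_1/2\le d\le d_1$. Both $mp$ and $d_1=np\cdot mp$ are at least $(1-o(1))\ln n$, so $\Lambda=o(d_1)$. By Lemmas~2 and~5 and Remark~4 of \citet{Ryb}, with high probability the following hold.
\begin{itemize}
\item[(a)] Every vertex has at most $4mp$ features and degree at most $12d_1$. Every feature is chosen by at most $\Lambda$ vertices.
\item[(b)] There is a set $V'$ outside which all degrees are at least $d_1/1000$. If $m\ge n^{24/25}$, no two vertices of $V'$ are within distance four. If $m<n^{24/25}$, then $|V'|\le n^{1/25}$, and the minimum degree is either less than two or at least $np/2$.
\end{itemize}
Suppose that the minimum degree is at least two, and let $K=2000$. Then {\bf P1} holds and $\SMALLv\subseteq V'$. If $m\ge n^{24/25}$, the number of vertices of $\SMALLv$ at distance one or two from $v$ is zero for $v\in\SMALLv$ and at most one for large $v$. If $m<n^{24/25}$, then $|V'|=o(np)$. In both cases {\bf P3} holds.

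It remains to show that $\|A-\hat p\one^T\one\|=o(d)$ in probability. Passing to subsequences, we may assume that $mp^2$ tends to a limit $a\in[0,1]$.

First let $a>0$. With high probability two given vertices $u,v$ have $(1+o(1))mp$ features each and $(2+o(1))mp$ features together. Given their features, the other vertices behave independently. Each of them is nonadjacent to $u$ with probability $e^{-a}+o(1)$, likewise to $v$, and to both with probability $e^{-2a}+o(1)$. So the $(u,v)$ entry of $(A-\hat p\one^T\one)^2$ is $o(n)$ in probability. All entries are at most $n$ in absolute value. Hence $\E\operatorname{tr}(A-\hat p\one^T\one)^4=o(n^4)$, as required.

Now let $a=0$. Fix a small $\eta>0$, and let $\beta\le\eta$ be small in terms of $\eta$. We show that with high probability
\begin{equation}\label{EqSmallSets}
\text{every set $X$ with $|X|\le\beta n$ spans at most $4\eta d_1|X|$ edges.}
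\end{equation}
Let $|X|=s=\sigma n$, and let $\xi_w$ be the number of vertices of $X$ which chose the feature $w$. By (a), the features with $\xi_w\le\eta np$ contribute at most $(\eta np/2)\cdot4mps=2\eta d_1s$ edges. The others contribute at most $\sum_wg_w$, where $g_w=\binom{\xi_w}2$ if $\eta np<\xi_w\le\Lambda$ and $g_w=0$ otherwise.

Put $\theta=\ln(1/\sigma)/(2\Lambda)$ and $u=\sigma^{3/4}np$. Using $e^x-1\le xe^x$ and $\Pra{\xi_w=j}\le(sp)^j/j!$, we get
\[
\E e^{\theta g_w}-1\le\frac{\theta u^2}2\sum_{j\ge2,\ j>\eta np}\frac{u^{j-2}}{(j-2)!}\le2\theta u^2 .
\]
Indeed, if $np\le4/\eta$ then $u\le1$ and the sum is at most $e$. Otherwise $j-2\ge\eta np/2\ge2eu$, so the term with index $j$ is at most $2^{-(j-2)}$. The $g_w$ are independent and $mu^2=\sqrt\sigma\,d_1s$. Therefore
\[
\Pr\Bigl\{\sum_wg_w\ge2\eta d_1s\Bigr\}\le e^{-\theta\eta d_1s}=\sigma^{s\eta d_1/(2\Lambda)} .
\]
There are at most $(e/\sigma)^s$ sets of size $s$, and $d_1/\Lambda\to\infty$. So a union bound proves \eqref{EqSmallSets}.

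Next we treat large sets. For a family $\Phi$ of pairs of vertices, let $N(\Phi)$ be the number of ways to choose a pair from $\Phi$ and a common feature of that pair. Its mean is $\mu=mp^2|\Phi|\le nd_1$. Janson's inequality \citep[Theorem~2.14]{JLR} states that $\Pra{N(\Phi)\le\mu-x}\le\exp(-x^2/(2\bar\Delta))$. Here $\bar\Delta$ is the sum of the joint probabilities over ordered pairs of equal or overlapping choices, and $\bar\Delta\le nd_1(1+2np)$. Since $d_1/(1+2np)\to\infty$, for each fixed $\zeta>0$ the bound for $x=\zeta nd_1$ is $o(3^{-n})$.

For all disjoint $X,Y$, apply this to the family of pairs between $X$ and $Y$ and to its complement. For the family of all pairs, $N(\Phi)$ has variance at most $\bar\Delta=o(n^2d_1^2)$, so the lower bounds also give upper bounds. The overcount caused by pairs with several common features has expectation at most $n^2(mp^2)^2=o(nd_1)$. Let $e(X,Y)$ be the number of edges between $X$ and $Y$. Then with high probability, for all disjoint $X$ and $Y$,
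\[
\operatorname{disc}(X,Y):=\bigl|e(X,Y)-\hat p|X||Y|\bigr|=o(nd_1).
\]

Let $|X|\le|Y|$. Using \eqref{EqSmallSets} if $|X\cup Y|\le\beta n$, and the last estimate otherwise, we get $\operatorname{disc}(X,Y)\le8\eta d_1|Y|$. By (a) we also have $\operatorname{disc}(X,Y)\le12d_1|X|$. Hence
\[
\operatorname{disc}(X,Y)\le10\sqrt\eta\,d_1\sqrt{|X||Y|}.
\]
We conclude with Lemma~3.3 of \citet{BL}. Suppose that a symmetric matrix has zero diagonal and rows of $\ell_1$-norm at most $\Delta$, and that for all disjoint $X,Y$ the sum of its entries over $X\times Y$ is at most $h\sqrt{|X||Y|}$ in absolute value, where $h\le\Delta$. The lemma states that its norm is $O(h(1+\ln(\Delta/h)))$. We apply it to $A-\hat p(\one^T\one-I)$ with $\Delta=13d_1$ and $h=10\sqrt\eta\,d_1$. Since $\eta$ is arbitrary and $\hat p=o(d)$, property {\bf P2} follows.
\end{proof}

\end{document}
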